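\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\s}{\mathbf S^1}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\cc}{\mathbf c}
\newcommand{\CX}{\mathcal X}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
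\newcommand{\ol}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\title{The SLE loop as an equilibrium of Malliavin's diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Malliavin's canonical Brownian motion on the homeomorphisms of the circle moves a Jordan curve by changing how its two sides are glued together. We add a drift, whose main term is the Weil--Petersson gradient of the Loewner energy. For each $\kappa\in(0,4)$ we show that the resulting equation has a stationary, reversible Markov solution whose law at every time is that of the $\SLE_\kappa$ loop. Almost surely the loop moves continuously and is a conformally removable Jordan curve at all times. Its shape converges to equilibrium.

This realizes the unitarizing measures of central charge greater than $25$ as equilibria of the Weil--Petersson diffusion, as envisaged by Malliavin. The link between the equation and SLE is the description of the loop as the seam between two independent Liouville quantum gravity surfaces.
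\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The theory of Sheffield \cite{She} and of Duplantier, Miller and Sheffield \cite{DMS} rests on a double description of one random object. A Liouville quantum gravity (LQG) surface carrying an \emph{independent} Schramm--Loewner evolution (SLE) is also a pair of \emph{independent} LQG surfaces glued by boundary length. We use this idea on a question about dynamics which those papers do not consider.

Malliavin \cite{Mal99} constructed a Brownian motion on the homeomorphisms of the circle, associated with the Weil--Petersson metric. His aim was a probability measure on Jordan curves that unitarizes the representations of the Virasoro algebra. It was to arise as the equilibrium of this Brownian motion with a suitable drift; see \cite{AM,AMT10,Mal08}. Such measures have since been found by other means, as SLE loop measures. To our knowledge the diffusion which has them as equilibria has not been constructed. We construct it, and our results are roughly the following.
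\begin{enumerate}
\item Malliavin's equation, with an explicit drift made from the Schwarzian derivative of the Riemann map, has a reversible Markov solution which preserves the law of the $\SLE_\kappa$ loop. See Theorem~\ref{thm:main}.
\item There are no exceptional times. The loop is carried along by bi-H\"older maps, so it never touches itself and is always determined by its welding. See Theorem~\ref{thm:flow}.
\item The shape of the loop is mixing, so a single trajectory recovers the law of SLE. See Theorem~\ref{thm:mixing}.
\end{enumerate}

\subsection{Loops and weldings}

Throughout we fix $\kappa\in(0,4)$ and set
\[ \gamma=\sqrt\kappa,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \cc=1+6Q^2 . \]
As $\kappa$ varies, $\cc$ takes every value in $(25,\infty)$. We write $\D$ for the unit disk, $\D^*$ for its exterior, and identify $\s$ with $\R/2\pi\Z$.

\begin{definition}
A {\bf loop} is a pair $x=(f,g)$ of conformal maps from $\D$ and $\D^*$ onto the inside $\Omega$ and the outside of a Jordan curve $\Gamma$. We require that $g(z)=z+O(1/z)$ at $\infty$ and that $g$ be H\"older continuous on $\s$. The {\bf welding} of $x$ is the homeomorphism $\psi=f^{-1}\circ g$ of $\s$. Its {\bf shape} is
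\[ \wh f(z)=\frac{f(z)-f(0)}{f'(0)}=z+\sum_{n\ge1}a_nz^{n+1}. \]
We put $\vartheta=-\log|f'(0)|$, which is non-negative. The set $\CX$ of loops carries the topology of uniform convergence of $f$ and $g$ on $\s$.
\end{definition}

The boundary of a H\"older domain is conformally removable \cite{JS}, so $\psi$ determines $x$. Since $\CX$ is a Borel subset of $C(\s)^2$, it does so measurably.

Consider the $\SLE_\kappa$ loop measure of Zhan \cite{Zhan}, restricted to curves which separate $0$ from $\infty$. Modulo dilations this is a finite measure, and we normalize it to have mass one. Given a sample, let $f$ be the inner Riemann map fixing $0$, precomposed with an independent uniform rotation. Then dilate and translate the picture so that $g(z)=z+O(1/z)$. The curve is locally an $\SLE_\kappa$, so $g$ is a.s.\ H\"older \cite{RS}. This defines a probability measure $\mu_1$ on $\CX$. For $\Delta\geq1$, let $\mu_\Delta$ be the probability measure proportional to
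\[ e^{-2(\Delta-1)\vartheta}\,d\mu_1 . \]
We fix $\Delta\ge 1$ and write $\mu=\mu_\Delta$. The case $\Delta=1$ is the SLE loop itself.

\subsection{Main results}

Let $Sf=(f''/f')'-\frac12(f''/f')^2$ be the Schwarzian derivative. To each loop we associate the power series
\begin{equation}\label{eq:B}
B(z)=\frac{\cc}{12}z^2S\wh f(z)+\Delta\left(\Big(\frac{z\wh f'(z)}{\wh f(z)}\Big)^2-1\right)=\sum_{k\geq1}B_kz^k
\end{equation}
and the vector field on the circle
\begin{equation}\label{eq:b}
b_x(\theta)=\frac12\im\lim_{\rho\uparrow1}\sum_{k\geq2}\frac{B_k\rho^ke^{ik\theta}}{k^3-k}.
\end{equation}
Lemma~\ref{lem:coeff} shows that the limit always exists. Our equation for a process $X_t$ of loops with weldings $\psi_t$ is
\begin{equation}\label{eq:sde}
d\psi_t(y)=\sum_{k\geq2}\frac{\cos(k\psi_t(y))\,dW^k_t+\sin(k\psi_t(y))\,d\wt W^k_t}{\sqrt{k^3-k}}+b_{X_t}(\psi_t(y))\,dt,\qquad y\in\s,
\end{equation}
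where $W^k,\wt W^k$ are independent Brownian motions. Without the last term this is Malliavin's canonical Brownian motion.

We understand \eqref{eq:sde} in the weak sense. That is, the processes $\psi_t(y)-\psi_0(y)-\int_0^tb_{X_s}(\psi_s(y))ds$, lifted to $\R$, are continuous martingales, and their covariations are
\[ \int_0^t\sum_{k\geq2}\frac{\cos\big(k(\psi_s(y)-\psi_s(y'))\big)}{k^3-k}\,ds . \]

\begin{theorem}[Existence and reversibility]\label{thm:main}
For every $\kappa\in(0,4)$ and $\Delta\geq1$ there is a stationary, reversible Markov process $(X_t)_{t\ge0}$ with continuous paths in $\CX$ which solves \eqref{eq:sde} and has law $\mu_\Delta$ at each time.
\end{theorem}

\begin{theorem}[Regularity at all times]\label{thm:flow}
Write $X_t=(f_t,g_t)$. For every $T<\infty$ there is $\alpha>0$ such that, a.s., the maps
\[ g_t\circ g_0^{-1}\colon\Gamma_0\to\Gamma_t\qquad\text{and}\qquad \psi_t\circ\psi_0^{-1}\colon\s\to\s \]
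and their inverses are $\alpha$-H\"older, uniformly in $t\in[0,T]$.
\end{theorem}

\begin{theorem}[Convergence to equilibrium]\label{thm:mixing}
Let $u$ be a bounded measurable function of the shape $\wh f$. Then $\E[u(X_t)\,|\,X_0]\to\int u\,d\mu$ in $L^2$ as $t\to\infty$. In particular, $T^{-1}\int_0^Tu(X_t)dt\to\int u\,d\mu$ a.s.
\end{theorem}

\begin{remark}
On smooth loops, the first term of \eqref{eq:B} describes the first variation of $\frac{\cc}{24}I$, where $I$ is the Loewner energy \cite{TT,Wang}. The second describes that of $2\Delta\vartheta$. Thus \eqref{eq:sde} is formally the Langevin equation for the potential $\frac{\cc}{24}I+2\Delta\vartheta$. We will not use this. An SLE loop has infinite energy, and the drift has infinite Weil--Petersson norm, so \eqref{eq:sde} cannot be solved by Girsanov's theorem.
\end{remark}

\begin{remark}
The process is the one associated with the closure of a Dirichlet form, and involves no choice of subsequence. We do not prove that \eqref{eq:sde} has only one solution.
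\end{remark}

\subsection{Outline}

Section~\ref{sec:background} discusses earlier work. Section~\ref{sec:prelim} computes how a loop responds to a smooth change of its welding, and states the result from LQG that we need. In Section~\ref{sec:ibp} we derive an integration by parts formula for $\mu$. We construct the process in Section~\ref{sec:construction} and show in Section~\ref{sec:flow} that it stays in $\CX$; this proves Theorems~\ref{thm:main} and~\ref{thm:flow}. Theorem~\ref{thm:mixing} is proved in Section~\ref{sec:mixing}, and Section~\ref{sec:questions} lists some questions.

\section{Background and motivation}\label{sec:background}

\subsection{The Weil--Petersson diffusion}

The flow \eqref{eq:sde} without drift was introduced in \cite{Mal99}, and its H\"older regularity was studied in \cite{AR,Fang}. Airault, Malliavin and Thalmaier \cite{AMT10} transferred it to Jordan curves. Their paper is the closest to ours, and the observation that the welding map of the unperturbed side is a martingale comes from it. The gradient flow of the Loewner energy without noise, on curves of finite energy, was studied in \cite{BBVW}.

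Airault and Malliavin \cite{AM} characterized unitarizing measures by an integration by parts formula. It was shown in \cite{AMT02} that no such measure exists modulo the full M\"obius group, which is why our loops carry the marked point $f(0)$.

\subsection{SLE loops as unitarizing measures}

Kontsevich and Suhov \cite{KS} connected Malliavin's measures with SLE, and Zhan \cite{Zhan} constructed the SLE loop measure. Ang, Holden and Sun \cite{AHS23} obtained it by welding two quantum disks, building on \cite{She,DMS}.

Its infinitesimal symmetries were studied in \cite{CP,GQW,BJ24}. The way in which the law of its welding transforms under diffeomorphisms of the circle was found by Fan and Sung \cite{FS} and by Baverez and Jego \cite{BJ25}; see also \cite{Fan,CHY}. We therefore make no claim of novelty for Proposition~\ref{prop:ibp}. We prove it in order to have it in our normalization and for our test functions. Determining a measure from such a formula through its moments, as we do in Section~\ref{sec:mixing}, is an idea of \cite{CP,BJ24}.

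These results concern a fixed time. What we add is the process: a solution of \eqref{eq:sde} with SLE as its equilibrium, which is well defined at all times and forgets its initial shape. Passing from integration by parts to a diffusion by a Dirichlet form is a classical method of stochastic quantization \cite{AlR}. It requires control of the coefficients on very rough curves, which Lemma~\ref{lem:coeff} supplies uniformly over $\CX$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Changing the welding}

Let $v$ be a real trigonometric polynomial, which we also regard as a Laurent polynomial in $z=e^{i\theta}$. Let $(\Phi_s)$ be the flow of $v(\theta)\partial_\theta$. By cutting off the vector field $izv(z)$, we extend $(\Phi_s)$ to a smooth flow on $\ol\D$ which, for small $s$, is holomorphic near $\s$.

Given $x=(f,g)$, let $F_s(\zeta)=\zeta+O(1/\zeta)$ be the quasiconformal map of $\C$ which has the Beltrami coefficient of $\Phi_s\circ f^{-1}$ in $\Omega$ and is conformal elsewhere. Then
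\[ \Phi_s\cdot x=(F_s\circ f\circ\Phi_s^{-1},\,F_s\circ g) \]
is the loop with welding $\Phi_s\circ\psi$. It depends smoothly on $s$ by \cite{AB}. We write
\[ D_vu(x)=\frac{d}{ds}u(\Phi_s\cdot x)\Big|_{s=0}, \]
extend $D_v$ complex-linearly in $v$, and put $L_k=D_{e^{ik\theta}}$. These operators come from a group action, so
\begin{equation}\label{eq:witt}
[L_m,L_n]=i(n-m)L_{m+n}.
\end{equation}

Let $\CP=\C[a_1,a_2,\dots]$, graded by giving $a_n$ weight $n$. Each $B_k$ is an element of $\CP$ of weight $k$, and so is the coefficient $p_k$ of $z^k$ in $(z\wh f'/\wh f)^2$. Set
\[ \lambda=f'(0),\qquad \wh g=\frac{g-f(0)}{\lambda},\qquad q_\zeta(z)=\frac{f'(z)^2}{f(z)-\zeta}\quad(\zeta\in\Gamma). \]
The function $q_\zeta$ is holomorphic in $\D$. We write $[z^n]q$ for the $n$th Taylor coefficient of $q$. The next lemma contains the variational formulas of Kirillov \cite{Kir}.

\begin{lemma}\label{lem:variation}
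Fix $k\neq0$ and expand $iz^{k+1}\wh f'(z)=\sum_j\pi_j\wh f(z)^j$ near $0$, so that $\pi_j\in\CP$ has weight $j-k-1$. Then
\begin{equation}\label{eq:var1}
L_k\wh f=-\sum_{j\geq2}\pi_j\wh f^{\,j},\qquad L_k\wh g=\sum_{j\leq1}\pi_j\wh g^{\,j},\qquad L_k\lambda=-\pi_1\lambda,\qquad L_kg=\lambda\sum_{j\leq-1}\pi_j\wh g^{\,j}.
\end{equation}
In particular, for $k\geq1$ and $y\in\s$,
\begin{equation}\label{eq:var2}
L_kg=0,\qquad L_kf=-iz^{k+1}f',\qquad L_{-k}g(y)=-i[z^{k-2}]q_{g(y)},\qquad L_{-k}\vartheta=\tfrac i2p_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be real and let $V=\partial_sF_s|_{s=0}$. This function is holomorphic off a compact subset of $\Omega$ and vanishes at $\infty$. Differentiating the definition of $\Phi_s\cdot x$ gives
\[ D_vg=V\circ g,\qquad D_vf+izv(z)f'=V\circ f\quad\text{near $\s$ in $\D$}. \]
So $V$ differs from $(izvf')\circ f^{-1}$ by a function holomorphic in $\Omega$. By Liouville's theorem, $V$ is the principal part of $(izvf')\circ f^{-1}$ at $f(0)$. This description is complex-linear in $v$.

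For $v=z^k$ it gives the formula for $L_kg$, and $L_kf=-\lambda\sum_{j\ge0}\pi_j\wh f^{\,j}$. Hence $L_kf(0)=-\lambda\pi_0$ and $L_k\lambda=-\lambda\pi_1$, and the rest of \eqref{eq:var1} follows.

If $k\geq1$ then $\pi_j=0$ for $j\leq1$, which gives the first two formulas of \eqref{eq:var2}. For $v=z^{-k}$, Cauchy's formula for the principal part reads
\[ V(\zeta)=-\frac1{2\pi i}\oint iz^{1-k}q_\zeta(z)\,dz , \]
which is the third. In this case $\pi_1=ip_k$. Since $L_{-k}\ol u=\ol{L_ku}$, the last formula follows from $\vartheta=-\frac12(\log\lambda+\log\ol\lambda)$.
\end{proof}

The functions
\begin{equation}\label{eq:gens}
e^{i\psi(y)},\quad g(y),\quad 1/\wh g(y),\quad \lambda,\quad a_n\qquad(y\in\s,\ n\geq1)
\end{equation}
are each bounded on $\CX$. Indeed $|g(y)|\leq2$, $|\wh g(y)|\geq1/4$ and $|\lambda|\leq1$, and the class of normalized univalent functions is compact. Let $\CC$ be the algebra of smooth functions of finitely many of the variables \eqref{eq:gens}. By \eqref{eq:var1}, and since $D_v\psi(y)=v(\psi(y))$, {\em the algebra $\CC$ consists of bounded functions and is stable under every $L_k$ with $k\neq0$.}

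\subsection{Quantum surfaces}

Let $P$ be the law of the boundary trace of the free boundary Gaussian free field (GFF) on $\D$. This is the distribution
\[ h=\sum_{n\neq0}h_ne^{in\theta},\qquad h_{-n}=\ol{h_n}, \]
where the $h_n$ with $n\geq1$ are independent, rotation invariant complex Gaussians with $\E|h_n|^2=1/n$. For $Y=h+c$ with $c\in\R$, let $\nu_Y$ be the LQG boundary measure, formally $e^{\gamma Y/2}d\theta$. It is non-atomic and has full support. For a fixed analytic diffeomorphism $\Phi$ of $\s$, we a.s.\ have the coordinate change rule \cite{DS,FS}
\begin{equation}\label{eq:coord}
\Phi_*\nu_Y=\nu_{\Phi\cdot Y},\qquad\text{where}\quad \Phi\cdot Y=Y\circ\Phi^{-1}+Q\log(\Phi^{-1})'.
\end{equation}

Put $\sigma=Q-\gamma$. Let $M$ be the law of $Y=h+c$ under the infinite measure $P(dh)e^{-\sigma c}dc$. Let $M=\int_0^\infty M_\ell\,d\ell$ be its disintegration according to the length $\ell=\nu_Y(\s)$.

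Let $G$ be the whole-plane GFF with covariance $-\log|z-w|+\log_+|z|+\log_+|w|$. The Liouville field with $\gamma$-insertions at $0$ and $\infty$ is
\begin{equation}\label{eq:LF}
\phi=G-\gamma\log|\cdot|-2\sigma\log_+|\cdot|+c,
\end{equation}
where $c$ is sampled independently from $e^{-2\sigma c}dc$.

The following is the welding theorem for quantum disks of \cite{AHS23}, in the form with one marked point in each disk \cite{ACSW}. The sphere and the disks are written as Liouville fields, as in \cite{AHS24,ARS}, and we retain only the boundary values.

\begin{theorem}\label{thm:welding}
Sample $\phi$ as in \eqref{eq:LF}. Independently sample $(f,g)$ from $\mu_1$, translated so that $f(0)=0$. Let $Y_+$ and $Y_-$ be the boundary values on $\s$ of $\phi\circ f+Q\log|f'|$ and $\phi\circ g+Q\log|g'|$. Then the law of $(Y_+,Y_-)$ is a constant multiple of
\[ \int_0^\infty\ell\,M_\ell\otimes M_\ell\,d\ell . \]
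The welding $\psi$ pushes $\nu_{Y_-}$ forward to $\nu_{Y_+}$. Given $(Y_+,Y_-)$, the point $\psi(1)$ is distributed according to $\nu_{Y_+}/\ell$.
\end{theorem}

Write $\omega_w$ for harmonic measure on $\Gamma$ seen from $w$. The harmonic extension of $Y_+$ to $\D$ is then
\begin{equation}\label{eq:H}
H(z)=(\phi,\omega_{f(z)})+Q\log|f'(z)|,
\end{equation}
and the mean of $Y_-$ is $(\phi,\omega_\infty)$.

\section{Welding and integration by parts}\label{sec:ibp}

Here we prove the identity which ties the drift in \eqref{eq:sde} to SLE.

\begin{proposition}\label{prop:ibp}
For every $u\in\CC$ and $k\geq1$,
\begin{equation}\label{eq:ibp}
\int L_{-k}u\,d\mu=i\int B_ku\,d\mu,\qquad \int L_ku\,d\mu=-i\int\ol{B_k}\,u\,d\mu .
\end{equation}
\end{proposition}

The proof uses both descriptions in Theorem~\ref{thm:welding}. Since the two sides are independent, changing $\psi$ amounts to changing a single Gaussian field, where we can integrate by parts. Since the field on the sphere is independent of the curve, we can average the resulting expression given the curve. We first remove the factors $e^{-\sigma c}$ by a Girsanov transform, as in \cite{ACSW}. Let $\Delta_*=Q^2/4$ and $\mu_*=\mu_{\Delta_*}$, and note that $2(\Delta_*-1)=\sigma^2/2$.

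\begin{lemma}\label{lem:coupling}
There is a coupling of $x\sim\mu_*$ with fields $h_+,h_-$ such that the following hold.
\begin{enumerate}
\item[(i)] The fields $h_\pm$ are independent with law $P$. The welding $\psi$ pushes the normalized measure $\nu_{h_-}$ to the normalized measure $\nu_{h_+}$, and given $h_\pm$ the point $\psi(1)$ is a sample from the latter.
\item[(ii)] Given $x$, translated so that $f(0)=0$, the harmonic extension of $h_+$ has, modulo additive constants, the law of
\[ z\mapsto (G,\omega_{f(z)})+Q\log|zf'(z)/f(z)| . \]
\end{enumerate}
\end{lemma}

\begin{proof}
In Theorem~\ref{thm:welding}, write $Y_\pm=h_\pm+c_\pm$, where $h_\pm$ have mean zero. Weight the measure by $e^{\sigma(c_++c_-)}\mathbf 1_{\{1\le\ell\le e\}}$.

The weight $e^{\sigma c}$ turns $M$ into $P(dh)dc=\frac2\gamma P(dh)\,d\ell/\ell$. So the weighted law of $(h_+,h_-,\ell)$ is a multiple of $P\otimes P\otimes d\ell/\ell$ with $\ell\in[1,e]$. It is finite, and after normalization it satisfies (i).

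We now compute the same measure given $x$. Let $\omega=\omega_0+\omega_\infty$ and $m=\int\log_+|z|\,d\omega$. For $z\in\Gamma$ we have
\[ \int\log|z-w|\,\omega_0(dw)=\log|z|,\qquad \int\log|z-w|\,\omega_\infty(dw)=0. \]
We also have $\int\log|z|\,d\omega=-\vartheta$. Therefore \eqref{eq:LF} and \eqref{eq:H} give
\[ \sigma(c_++c_-)=\sigma(G,\omega)-\sigma^2\vartheta-2\sigma^2m+2\sigma c. \]
The term $2\sigma c$ turns the law of $c$ into Lebesgue measure. Since $\ell$ is $e^{\gamma c/2}$ times a function of $(G,x)$, integrating out $c$ over $\{1\le\ell\le e\}$ yields a constant.

The covariance of $(G,\omega)$ with $G(z)$, for $z\in\Gamma$, is $-\log|z|+2\log_+|z|+m$. So its variance is $\vartheta+4m$. By the Cameron--Martin theorem, the law of $x$ is multiplied by
\[ \exp\big(\tfrac12\sigma^2(\vartheta+4m)-\sigma^2\vartheta-2\sigma^2m\big)=e^{-\sigma^2\vartheta/2}, \]
and hence becomes $\mu_*$. On $\Gamma$, the field $\phi$ becomes $G-Q\log|\cdot|$ plus a constant. Inserting this in \eqref{eq:H} gives (ii).
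\end{proof}

For a field $h$ with harmonic extension $H$, and with $\partial=\partial/\partial z$, define
\[ T(z)=Q(z\partial)^2H-(z\partial H)^2=\sum_{k\geq1}T_kz^k,\qquad T_k=Qk^2h_k-\sum_{\substack{n+m=k\\ n,m\geq1}}nm\,h_nh_m . \]
This is the stress tensor of the free field.

\begin{lemma}\label{lem:stress}
In the coupling of Lemma~\ref{lem:coupling}, $\E[T_k(h_+)\,|\,x]=B_k^*$, where $B^*$ is \eqref{eq:B} with $\Delta=\Delta_*$.
\end{lemma}

\begin{proof}
We use (ii). Let $H^0(z)=(G,\omega_{f(z)})$. The Green's function of $\Omega$ at $(f(z),f(w))$ is $\log|1-z\ol w|-\log|z-w|$. So the covariance of $H^0(z)$ and $H^0(w)$ is
\[ -\log\left|\frac{f(z)-f(w)}{z-w}\right|-\log|1-z\ol w|, \]
up to terms which depend on one variable only. Applying $\partial_z\partial_w$ and letting $w\to z$ gives $\E[(\partial H^0(z))^2]=-Sf(z)/12$.

The deterministic part of $H$ is $Q\log|F'(\log z)|$, where $F=\log\circ f\circ\exp$. Its contribution to $T$ is
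\[ \frac{Q^2}2SF(\log z)=\frac{Q^2}2z^2Sf(z)+\frac{Q^2}4\left(\Big(\frac{zf'(z)}{f(z)}\Big)^2-1\right), \]
by the chain rule for the Schwarzian. The remaining terms of $T$ are linear in $H^0$ and have mean zero. Adding the two contributions gives the claim, because $\frac1{12}+\frac{Q^2}2=\frac{\cc}{12}$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $v=\sum_{k\neq0}v_ke^{ik\theta}$ be a real trigonometric polynomial with flow $(\Phi_s)$, and put $\tau_v=\sum_{k\geq1}(iv_{-k}T_k-iv_k\ol{T_k})$. Let $h\sim P$, and let $J$ be a bounded measurable function on distributions modulo constants. Then
\begin{equation}\label{eq:gauss}
\E[J(\Phi_s\cdot h)]-\E[J(h)]=\int_0^s\E[J(\Phi_r\cdot h)\,\tau_v(h)]\,dr .
\end{equation}
\end{lemma}

\begin{proof}
Both sides are integrals of $J$ against finite signed measures. So we may take $J(h)=e^{i(h,\chi)}$, where $\chi$ is smooth with mean zero and $(h,\chi)=\sum h_n\chi_{-n}$. Up to constant factors, this class of functions is preserved by $\Phi_r$. It is therefore enough to compare the derivatives of the two sides at $s=0$.

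The derivative of $\Phi_s\cdot h$ is $\delta h=-vh'-Qv'$. For every polynomial $K$ in linear functionals of $h$,
\[ \E[J(h)K(h)]=\E[J(h)]\,\E[K(h+\eta)],\qquad \eta_n=i\chi_n/|n| . \]
So the derivative of the left side of \eqref{eq:gauss} is $\E[J]\sum_n|n|\eta_{-n}(\delta\eta)_n$. This series converges absolutely and is linear in $v$. For $v=e^{-ik\theta}$ with $k\geq1$ it equals
\[ iQk^2\eta_k-i\sum_{n+m=k}|n|m\,\eta_n\eta_m=iT_k(\eta), \]
since $|n|m+|m|n$ vanishes when $n$ and $m$ have opposite signs. On the other hand, $\E[h_nh_m]=0$ for $n,m\geq1$, so $\E[J\,T_k(h)]=\E[J]\,T_k(\eta)$. The case $v=e^{ik\theta}$ is the same with the signs of all indices reversed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ibp}]
Work in the coupling of Lemma~\ref{lem:coupling}. Let $J(h_+)$ be the average of $u(x)$ over $h_-$ and $\psi(1)$, as specified by (i). Here $x$ is read off from its welding, and we give $u$ the value $0$ on homeomorphisms which are not weldings of loops.

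By \eqref{eq:coord}, replacing $h_+$ by $\Phi_s\cdot h_+$ replaces $\psi$ by $\Phi_s\circ\psi$. Thus $J(\Phi_s\cdot h_+)=\E[u(\Phi_s\cdot x)\,|\,h_+]$ a.s. Since $u$ and $D_vu$ are bounded, we may differentiate \eqref{eq:gauss} at $s=0$. This gives
\[ \E[D_vu(x)]=\E[u(x)\tau_v(h_+)]. \]
By Lemma~\ref{lem:stress}, this is \eqref{eq:ibp} for $\Delta=\Delta_*$.

For general $\Delta$, apply this case to $u\,\chi(\vartheta/n)e^{2(\Delta_*-\Delta)\vartheta}\in\CC$, where $\chi$ is smooth, compactly supported and equal to $1$ near $0$. By \eqref{eq:var2}, $L_{-k}\vartheta=ip_k/2$ is bounded. So we may let $n\to\infty$ by dominated convergence under $\mu_\Delta$. The result is the first identity in \eqref{eq:ibp}, because $B_k=B^*_k-(\Delta_*-\Delta)p_k$. The second is its complex conjugate.
\end{proof}

\section{Construction of the diffusion}\label{sec:construction}

Let $(v_j)$ list the fields $(k^3-k)^{-1/2}\cos k\theta$ and $(k^3-k)^{-1/2}\sin k\theta$ with $k\geq2$. Let $k(j)$ be the frequency of $v_j$, and let $D_j=D_{v_j}$. In real form, Proposition~\ref{prop:ibp} says that
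\begin{equation}\label{eq:ibpreal}
\int D_ju\,d\mu=\int\beta_ju\,d\mu\qquad(u\in\CC).
\end{equation}
Here $\beta_j=-(k^3-k)^{-1/2}\im B_k$ for a cosine, and $\beta_j=-(k^3-k)^{-1/2}\re B_k$ for a sine.

Let $\CA\subset\CC$ consist of the real smooth functions of finitely many of the variables $e^{i\psi(y)}$ and $g(y)$. It is dense in $L^2(\mu)$. Our generator will be
\begin{equation}\label{eq:gen}
\CL u=\lim_{\rho\uparrow1}\frac12\sum_{k\geq2}\rho^k\sum_{j:\,k(j)=k}(D_j^2u-\beta_jD_ju),\qquad u\in\CA .
\end{equation}
We extend it to complex functions by linearity.

\subsection{Bounds on the coefficients}

Let $\Lambda(\delta)=\log(4e/\delta)$, which is at least $1$ for $\delta\leq4$. In this section and the next, deterministic constants depend only on $\kappa$ and $\Delta$ unless we say otherwise.

\begin{lemma}\label{lem:coeff}
Let $Z(y)$ stand for either $e^{i\psi(y)}$ or $g(y)$. The limit \eqref{eq:gen} exists for $u=Z(y)$, and the convergence is bounded on $\CX$. For all loops and all $y,y'\in\s$, with $\delta=|Z(y)-Z(y')|$, we have
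\begin{equation}\label{eq:one}
\sum_j|D_jZ(y)|^2+|\CL Z(y)|\leq C,
\end{equation}
\begin{equation}\label{eq:two}
\sum_j|D_jZ(y)-D_jZ(y')|^2\leq C\delta^2\Lambda(\delta),\qquad |\CL Z(y)-\CL Z(y')|\leq C\delta\Lambda(\delta).
\end{equation}
Moreover, the limit \eqref{eq:b} exists, and $\CL e^{i\psi(y)}=\big(ib_x(\psi(y))-\frac18\big)e^{i\psi(y)}$.
\end{lemma}

\begin{proof}
Every univalent function on $\D$ satisfies
\[ |Sf(z)|\leq \frac{6}{(1-|z|^2)^{2}},\qquad \left|\frac{z\wh f'(z)}{\wh f(z)}\right|\leq\frac{1+|z|}{1-|z|}. \]
So $\wt B(z)=\sum_{k\geq2}B_kz^{k-2}$ obeys
\begin{equation}\label{eq:nehari}
|\wt B(z)|\leq C(1-|z|)^{-2}.
\end{equation}

\emph{The welding.} Let $w(z)=\sum_{k\geq2}B_kz^{k+1}/(k^3-k)$. Then $w'''=\wt B$, so $|w'(z)|\leq C\log(e/(1-|z|))$. Hence $w$ extends to $\ol\D$ with modulus of continuity $C\delta\Lambda(\delta)$. The function $b_x(\theta)=\frac12\im(e^{-i\theta}w(e^{i\theta}))$ is therefore bounded and has such a modulus too. From the values of the $\beta_j$, it is the bounded limit of $-\frac12\sum_j\rho^{k(j)}\beta_jv_j(\theta)$.

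We have $D_j\psi(y)=v_j(\psi(y))$. The sum of $v_jv_j'$ over each frequency vanishes, and $\sum_jv_j^2=1/4$. Finally,
\[ \sum_j|v_j(\theta)-v_j(\theta')|^2=\sum_{k\geq2}\frac{4\sin^2(k(\theta-\theta')/2)}{k^3-k}\leq C\delta^2\Lambda(\delta),\qquad\delta=|e^{i\theta}-e^{i\theta'}| . \]
All the claims about $e^{i\psi(y)}$ follow by the chain rule.

\emph{The outer map.} Let $\zeta=g(y)$ and $q=q_\zeta$. The sum of $D_j^2$ over frequency $k$ is a multiple of $L_kL_{-k}+L_{-k}L_k$. By \eqref{eq:var2}, $L_kg=0$ and
\[ L_kq=-i\big(z^{k+1}q'+2(k+1)z^kq\big)=O(z^k). \]
So $L_kL_{-k}g(y)=-i[z^{k-2}]L_kq=0$, and the second order part of \eqref{eq:gen} vanishes on $g(y)$.

Again by \eqref{eq:var2}, the derivatives of $g(y)$ along $\cos k\theta$ and $\sin k\theta$ are $-\frac i2[z^{k-2}]q$ and $\frac12[z^{k-2}]q$. Since $\int_\D|z|^{2k-4}(1-|z|^2)^2dA=2\pi/(k^3-k)$, we get
\begin{align}
\sum_j|D_jg(y)|^2&=\frac1{4\pi}\int_\D|q(z)|^2(1-|z|^2)^2dA(z),\label{eq:qv}\\
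-\frac12\sum_j\rho^{k(j)}\beta_jD_jg(y)&=\frac{\rho^2}{8\pi}\int_\D\ol{\wt B(\rho z)}\,q(z)(1-|z|^2)^2dA(z).\label{eq:drift}
\end{align}
The same formulas hold for $g(y)-g(y')$, with $q=q_\zeta-q_{\zeta'}$ and $\zeta'=g(y')$.

Change variables to $w=f(z)$. We have $\Omega\subset B(0,2)$, and Koebe's theorem gives
\[ (1-|z|^2)|f'(z)|\leq4\operatorname{dist}(w,\Gamma)\leq4\min(|w-\zeta|,|w-\zeta'|). \]
So \eqref{eq:qv} is at most a constant times the area of $\Omega$. By \eqref{eq:nehari}, the integrand in \eqref{eq:drift} is at most $C|q|$, and $\int_\D|q_\zeta|\,dA=\int_\Omega|w-\zeta|^{-1}dA\leq C$. This proves \eqref{eq:one}, and dominated convergence gives the limit as $\rho\uparrow1$.

For the difference, the two left sides in \eqref{eq:two} are respectively at most
\[ C\delta^2\int_{B(0,2)}\frac{dA(w)}{\max(|w-\zeta|,|w-\zeta'|)^2}\qquad\text{and}\qquad C\delta\int_{B(0,2)}\frac{dA(w)}{|w-\zeta||w-\zeta'|}. \]
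Both integrals are at most $C\Lambda(\delta)$.
\end{proof}

By the chain rule, \eqref{eq:gen} converges boundedly for every $u\in\CA$. Moreover $\sum_j(D_ju)^2$ is bounded, and for smooth $F$,
\begin{equation}\label{eq:chain}
\CL F(u)=F'(u)\CL u+\frac12F''(u)\sum_j(D_ju)^2 .
\end{equation}

\subsection{The semigroup and the process}

For $u,u'\in\CA$ define
\[ \CE(u,u')=\frac12\sum_j\int D_ju\,D_ju'\,d\mu . \]

\begin{lemma}\label{lem:form}
The form $\CE$ is closable in $L^2(\mu)$. Its closure generates a symmetric Markov semigroup $(P_t)$ with $P_t1=1$. The domain of the generator contains $\CA$, and on $\CA$ the generator equals $\CL$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:ibpreal} to $u'D_ju\in\CC$. This gives
\[ \int D_ju\,D_ju'\,d\mu=-\int u'(D_j^2u-\beta_jD_ju)\,d\mu . \]
Multiply by $\rho^{k(j)}/2$, sum over $j$, and let $\rho\uparrow1$. We obtain $\CE(u,u')=-\int u'\CL u\,d\mu$. So $-\CL$ is a densely defined, symmetric, non-negative operator. Its form is therefore closable, and the closure is the form of its Friedrichs extension.

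If $F$ is smooth with $|F'|\leq1$, then $F(u)\in\CA$ and $\CE(F(u),F(u))\leq\CE(u,u)$. Hence the closure is a Dirichlet form \cite[Section I.4]{MR}. Finally $\CL1=0$.
\end{proof}

Since $\CX$ is a standard Borel space, there is a stationary Markov process $(X_t)$ with law $\mu$ and semigroup $(P_t)$. It is reversible because $P_t$ is symmetric. We now choose a good version of it.

Let $u\in\CA$ and let $a$ be in the range of $u$. By \eqref{eq:chain},
\[ |\CL(u-a)^2|\leq C_u,\qquad|\CL(u-a)^4|\leq C_u(u-a)^2. \]
Apply the identity $P_tu'=u'+\int_0^tP_s\CL u'\,ds$ to the powers of $u$, and take $a=u(X_0)$. This gives first $\E[(u(X_t)-u(X_0))^2]\leq C_ut$, and then
\[ \E[(u(X_t)-u(X_0))^4]\leq C_u^2t^2 . \]
By Kolmogorov's criterion, $u(X_t)$ has a continuous modification.

Fix a countable dense set $N\subset\s$, and take continuous modifications $Z_t(y)$ of $e^{i\psi_t(y)}$ and $g_t(y)$ for $y\in N$. These coordinates define a Borel injection of $\CX$. We redefine $X_t$ as the loop with these coordinates if there is one, and as a fixed loop otherwise. This is a progressively measurable modification. By Lemma~\ref{lem:form} and \eqref{eq:chain}, for every $u\in\CA$ the process
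\begin{equation}\label{eq:mp}
u(X_t)-u(X_0)-\int_0^t\CL u(X_s)\,ds
\end{equation}
has a continuous modification which is a martingale with bracket $\int_0^t\sum_j(D_ju)^2(X_s)\,ds$.

\section{The loop stays simple}\label{sec:flow}

So far the coordinates describe a loop only for almost every time. To reach all times we use the following lemma, which involves no complex analysis. The idea is that \eqref{eq:two} yields an estimate with an arbitrarily large exponent on a short time interval, and that the length of this interval does not depend on the configuration. Logarithmic estimates of this kind go back to \cite{Mal99,AR}.

\begin{lemma}\label{lem:holder}
Let $Z_t(y)$, for $y$ in a countable set $N$, be continuous complex semimartingales in a filtration $(\CF_t)$. Assume that $|Z_t(y)|\leq2$ and that the points $Z_0(y)$ are distinct. For $y\neq y'$ let $\delta_t=|Z_t(y)-Z_t(y')|$. Assume that $Z_t(y)-Z_t(y')$ has drift at most $C\delta_t\Lambda(\delta_t)\,dt$ in absolute value, and total quadratic variation at most $C\delta_t^2\Lambda(\delta_t)\,dt$.

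Then for every $T$ there is a deterministic $\alpha>0$ and an a.s.\ finite $K$ such that, for all pairs $y\ne y'$,
\[ K^{-1}\delta_0^{1/\alpha}\leq\delta_t\leq K\delta_0^\alpha\qquad(0\le t\leq T). \]
\end{lemma}

\begin{proof}
We prove this for $\alpha=1/2$ and a small $T=t_0$ which depends only on $C$. The general case follows by applying the result on successive intervals of length $t_0$. All probabilities below are conditional on $\CF_0$.

\emph{One pair.} By It\^o's formula, $Y_t=\Lambda(\delta_t)$ has drift and quadratic variation at most $C'Y_t\,dt$, as long as $\delta_t>0$. Fix $M\geq2Y_0$ and stop $Y$ when it reaches $M$. If $t_0$ is small, the drift accumulated by time $t_0$ is at most $M/8$. The quadratic variation is at most $C'Mt_0$. So the exponential martingale inequality, after decreasing $t_0$, gives
\begin{equation}\label{eq:pair}
\p\Big[\sup_{t\leq t_0}Y_t\geq M\Big]\leq2e^{-30M},\qquad\p\Big[\inf_{t\leq t_0}Y_t\leq Y_0/2\Big]\leq4e^{-30Y_0}.
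\end{equation}
For the second bound we take $M=2Y_0$.

\emph{Upper bound.} Choose increasing $\CF_0$-measurable sets $N_n$ whose union is $N$, such that $Z_0(N_n)$ is $2^{-n}$-dense in $Z_0(N)$ and $\#N_n=O(4^n)$. Consider the $O(16^n)$ pairs in $N_{n+1}$ with $\delta_0\leq2^{2-n}$. By \eqref{eq:pair}, each has $\sup_{t\le t_0}\delta_t=O(2^{-n/2})$, except on an event of probability $O(2^{-30n})$. The Borel--Cantelli lemma and chaining give $\delta_t\leq K\delta_0^{1/2}$ for all pairs in $N$ and all $t\leq t_0$.

\emph{Lower bound.} Consider the $O(2^{20n})$ pairs in $N_{5n}$ with $\delta_0\geq2^{-n-1}$, and use \eqref{eq:pair} with $M=2\Lambda(2^{-n-1})$. It shows that a.s., for all large $n$, each of them has $\inf_{t\le t_0}\delta_t\geq c4^{-n}$. Here $c>0$ is an absolute constant.

Now take any pair with $\delta_0\geq2^{-n}$. Its points start within $2^{-5n}$ of the points of such a pair. By the upper bound, they stay within $K2^{-5n/2}$ of them. Hence $\inf_{t\le t_0}\delta_t\geq c4^{-n}/2$ once $n$ is large. This gives $\delta_t\geq K^{-1}\delta_0^2$ after increasing $K$.
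\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:flow}]
By \eqref{eq:two} and \eqref{eq:mp}, Lemma~\ref{lem:holder} applies to both $e^{i\psi_t(y)}$ and $g_t(y)$. At time $0$ these are continuous injective functions of $y\in\s$. So a.s., for every $t$, they extend from $N$ to continuous injective functions on $\s$, with the bounds claimed in Theorem~\ref{thm:flow}.

The extensions are equicontinuous for $t\leq T$, and continuous in $t$ at the points of $N$. Hence they are continuous in $t$ in the uniform norm. In particular, each $\psi_t$ is an orientation preserving homeomorphism of $\s$. Each $g_t$ is H\"older on $\s$, because $g_0$ is.

Put $f_t=g_t\circ\psi_t^{-1}$ on $\s$; this is also continuous in $t$. Almost surely, for all rational $t$, the pair $(f_t,g_t)$ gives the boundary values of a loop. Let $t$ be arbitrary and take rationals $t_n\to t$. By the maximum principle, $f_{t_n}$ and $g_{t_n}(z)-z$ converge uniformly on the closed disks. The limits $f_t$ and $g_t$ are univalent by Hurwitz's theorem, and they map $\s$ homeomorphically onto one Jordan curve. So they are Riemann maps of its two sides.

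Thus $X_t=(f_t,g_t)\in\CX$ for all $t$, and $t\mapsto X_t$ is continuous. Finally, apply \eqref{eq:mp} to smooth functions of $\psi(y)$ and $\psi(y')$. By Lemma~\ref{lem:coeff} the drift of $\psi_t(y)$ is $b_{X_t}(\psi_t(y))$. The covariation rate is $\sum_jv_j(\psi_t(y))v_j(\psi_t(y'))$. This is \eqref{eq:sde}.
\end{proof}

\begin{remark}
Precomposing $f$ with a rotation preserves $\mu$, $\CA$ and $\CE$, so it commutes with $P_t$. Hence the marked curve $(\Gamma_t,f_t(0))$ is itself a reversible Markov process.
\end{remark}

\section{Convergence to equilibrium}\label{sec:mixing}

We show that an invariant function of the semigroup is orthogonal to all centered polynomials in the Taylor coefficients of the shape. By Lemma~\ref{lem:variation}, for $k\geq1$ the operator $L_k$ acts on $\CP$ as
\[ L_k=-i\Big(\frac{\partial}{\partial a_k}+\sum_{m\geq1}(m+1)a_m\frac{\partial}{\partial a_{m+k}}\Big). \]
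It lowers the weight by $k$. The operator $R_k=-L_{-k}+iB_k$ also acts on $\CP$, and raises the weight by $k$.

{\em A polynomial killed by every $L_k$ with $k\ge1$ is constant.} Indeed, if $a_n$ is the last variable on which $p$ depends, then $L_np=-i\,\partial p/\partial a_n\neq0$.

For a finite real signed measure $m$ on $\CX$, put $\langle p,q\rangle_m=\int p\ol q\,dm$. If $m$ satisfies \eqref{eq:ibp} for a given $k$, then taking $u=p\ol q$ shows that
\begin{equation}\label{eq:adj}
\langle L_kp,q\rangle_m=\langle p,R_kq\rangle_m\qquad(p,q\in\CP).
\end{equation}

\begin{lemma}\label{lem:moments}
Suppose that $m$ has total mass zero and satisfies \eqref{eq:adj} for all $k\geq2$. Then the image of $m$ under $x\mapsto\wh f$ is zero.
\end{lemma}

\begin{proof}
We first draw two conclusions from the fact that $\mu$ satisfies \eqref{eq:adj} for all $k\geq1$.

First, $\langle\cdot,\cdot\rangle_\mu$ is positive definite. By \eqref{eq:adj} and the Cauchy--Schwarz inequality, its null space is stable under each $L_k$. A non-zero null polynomial whose top weight is minimal would be killed by all the $L_k$. It would thus be constant, which is impossible.

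Second, let $\CP_n$ be the finite-dimensional space of polynomials of weight $n\geq1$. Then
\begin{equation}\label{eq:span}
\CP_n=\sum_{k=1}^nR_k\CP_{n-k}.
\end{equation}
Indeed, if $p\in\CP_n$ is $\mu$-orthogonal to the right side, then $L_kp=0$ for all $k$, so $p=0$.

Next we extend \eqref{eq:adj} for $m$ to $k=1$. As $B_2$ has weight $2$, we have $L_3B_2=0$. So \eqref{eq:witt} gives $[L_3,R_2]=5iL_1$ on $\CP$. Taking adjoints for the positive definite form $\langle\cdot,\cdot\rangle_\mu$ gives $[L_2,R_3]=-5iR_1$. These two operator identities, with the cases $k=2,3$ of \eqref{eq:adj} for $m$, imply the case $k=1$.

Now we show that $\langle p,q\rangle_m=0$ for homogeneous $p$ and $q$, by induction on the sum of their weights. When this sum is zero, the claim holds because $m$ has mass zero. Otherwise we may assume by symmetry that $q$ has positive weight. By \eqref{eq:span} we can write $q=\sum_kR_kq_k$, and then
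\[ \langle p,q\rangle_m=\sum_k\langle L_kp,q_k\rangle_m=0 . \]
Each $a_n$ is bounded, so the Stone--Weierstrass theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
We may assume that $u$ is real and $\int u\,d\mu=0$. By the spectral theorem, $P_tu$ converges in $L^2(\mu)$ to the projection $u_\infty$ of $u$ onto the kernel of the generator. We have $\CE(u_\infty,u_\infty)=0$ and $\int u_\infty\,d\mu=0$.

Choose $u_n\in\CA$ with $u_n\to u_\infty$ in $L^2(\mu)$ and $\CE(u_n,u_n)\to0$. For $\varphi\in\CC$, apply \eqref{eq:ibpreal} to $u_n\varphi$ and let $n\to\infty$. This gives
\[ \int(D_j\varphi-\beta_j\varphi)\,u_\infty\,d\mu=0\qquad\text{for all }j. \]
So the signed measure $m=u_\infty\mu$ satisfies \eqref{eq:ibp}, and hence \eqref{eq:adj}, for all $k\geq2$. Since $u$ is a function of $\wh f$, Lemma~\ref{lem:moments} yields
\[ \int u_\infty^2\,d\mu=\int u\,u_\infty\,d\mu=\int u\,dm=0 . \]
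Thus $P_tu\to0$. The time averages converge a.s.\ by Birkhoff's theorem. Their variance tends to zero because $\int u\,P_tu\,d\mu\to0$, so the limit is $0$.
\end{proof}

\section{Open Questions}\label{sec:questions}

We have built the process from its equilibrium. The estimates of Lemma~\ref{lem:coeff} hold for every loop, which suggests that more is true.

\begin{question}
Does \eqref{eq:sde} have a unique solution from every initial loop, and is it a strong solution?
\end{question}

\begin{question}
Is the convergence in Theorem~\ref{thm:mixing} exponentially fast, at least for small $\kappa$?
\end{question}

\begin{question}
Is there an analog of Theorem~\ref{thm:main} for $\kappa=4$, where the two sides of the loop are no longer H\"older domains?
\end{question}

\end{document}
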